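\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newcommand{\parhead}[1]{\medskip\noindent{\bfseries\boldmath #1}\quad}

\title{Optimal Dimension Reduction for Doubling Subsets of $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brinkman and Charikar showed that embedding an $n$-point subset of $\ell_1$ into $\ell_1^m$ with distortion $D$ can require $m=n^{\Omega(1/D^2)}$. Lee, Mendel and Naor showed that this happens already for sets of constant doubling dimension.

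We prove a matching upper bound. For an absolute constant $C$, every $n$-point subset of $\ell_1$ of doubling dimension $\lambda$ embeds with distortion $D$ in dimension $O(n^{C/D^2}\log^3 n)$, provided that $D\ge C\sqrt{\lambda}\,(\log\log n)^{3/2}$. For doubling sets, the worst-case distortion in dimension $m$ is therefore $\Theta(\sqrt{\log n/\log m})$ throughout the range $\log^6 n\le m\le n^{1/(\log\log n)^3}$.

We also show that distortion $1+\eps$ can require dimension $n^{1-O(\eps\log(1/\eps))}$, even for doubling sets. The previous lower bound was $n^{1-O(1/\log(1/\eps))}$.
\end{abstract}

\section{Introduction}

This paper is about \emph{dimension reduction in $\ell_1$}: given finitely many vectors, we want to replace them by vectors with few coordinates that have roughly the same pairwise $\ell_1$ distances.

Formally, a set $X\subset\ell_1$ \emph{embeds into $\ell_1^m$ with distortion $D$} if there is a map $f\colon X\to\R^m$, not necessarily linear, such that
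\[
 \|x-y\|_1\le\|f(x)-f(y)\|_1\le D\,\|x-y\|_1\qquad\text{for all }x,y\in X .
\]
The set has \emph{doubling dimension} at most $\lambda$ if every ball in $X$ is covered by $2^\lambda$ balls of half the radius. We always take $\lambda\ge1$, and we speak of \emph{doubling sets} when $\lambda=O(1)$. Every $n$-point set has doubling dimension at most $\log n$, where $\log$ is to base $2$. Our question is the following.
\begin{center}
\emph{How many coordinates are needed to embed $n$ points of $\ell_1$ with distortion $D$?}
\end{center}

\subsection{Motivation}

\parhead{From sparse vectors to point sets.}
A matrix with the restricted isometry property reduces the dimension of one particular set, the $k$-sparse vectors. In $\ell_1$ this takes $\widetilde O(k)$ rows~\cite{BGIKS}, just as in $\ell_2$. Allen-Zhu, Gelashvili and Razenshteyn~\cite{AGR} showed that in every other $\ell_p$ the answer is $\widetilde\Theta(k^p)$. They compare this with linear dimension reduction for arbitrary point sets, for which they note the lack of tight bounds.

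For point sets in $\ell_2$, the Johnson--Lindenstrauss lemma~\cite{JL} gives dimension $O(\log n)$ through a linear map. For $p\ne2$, linear maps of constant distortion can require $\Omega(n)$ dimensions~\cite{CS,LMN}, so substantial savings must come from nonlinear maps. For fixed $1<p<\infty$, such maps were recently shown to reach dimension $n^{o(1)}$~\cite{OAI}, although $O(\log n)$ is impossible for $p>2$~\cite{NaorRen}. The case $p=1$ behaves differently. See~\cite{Naor} for a survey.

\parhead{Known constructions and limitations.}
Brinkman and Charikar~\cite{BC} proved the lower bound $m=n^{\Omega(1/D^2)}$, and other proofs appear in~\cite{LN,Regev}. Lee, Mendel and Naor~\cite{LMN} found arbitrarily large $n$-point subsets of $\ell_1$ of doubling dimension $O(1)$ for which the same bound holds for every $D$. For distortion $1+\eps$, Andoni, Charikar, Neiman and Nguyen~\cite{ACNN} proved $m\ge n^{1-O(1/\log(1/\eps))}$.

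The upper bounds in the literature are far from these. Newman and Rabinovich~\cite{NR} obtain dimension $O(n/\eps^2)$ with distortion $1+\eps$, and a bound of $O(n/D)$ for large $D$ is due to Andoni, Naor and Neiman (see~\cite{Naor}). At distortion $O(\sqrt{\log n})$ one can pass through Hilbert space and reach dimension $O(\log n)$, by the theorem of Chang, Naor and Ren~\cite{CNR}. Small dimension is also available under weaker requirements, such as preserving a snowflake of the metric, a bounded range of distances, or near neighbors~\cite{GK,BG,EMP}.

The result closest to ours is that of Brinkman, Karagiozova and Lee~\cite{BKL}. They obtain dimension $n^{O(1/D^2)}$ for shortest-path metrics of series-parallel graphs, a class that contains the examples of~\cite{BC,LMN}.

\subsection{Our results}

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|l|}
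\hline
distortion & doubling dimension & dimension $m$ & references\\
\hline
$1+\eps$ & any & $\le O(n/\eps^2)$ & \cite{NR}\\
$1+\eps$ & any & $\ge n^{1-O(1/\log(1/\eps))}$ & \cite{ACNN,Regev}\\
$1+\eps$ & $O(1)$ & $\ge\frac14 n^{1-O(\eps\log(1/\eps))}$ & Theorem~\ref{thm:lower}\\
\hline
$D$ & $O(1)$ & $\ge n^{\Omega(1/D^2)}$ & \cite{BC,LMN}\\
$D\ge C\sqrt\lambda\,(\log\log n)^{3/2}$ & $\lambda$ & $\le n^{O(1/D^2)}\cdot O(\log^3n)$ & Theorem~\ref{thm:main}\\
$O(\sqrt{\log n})$ & any & $\le O(\log n)$ & \cite{CNR,JL}\\
\hline
\end{tabular}
\caption{Worst-case dimension for $n$-point subsets of $\ell_1$.}
\end{table}

\parhead{The upper bound.}
Theorem~\ref{thm:main} embeds every $n$-point subset of $\ell_1$ of doubling dimension $\lambda$ into $\ell_1^m$, for $m\ge\log^6n$ and large $n$, with distortion
\[
 O\left(\sqrt{\frac{\log n}{\log m}}+\sqrt\lambda\,(\log\log n)^{3/2}\right).
\]
The first term is the Brinkman--Charikar lower bound, and its constant does not depend on $\lambda$. It dominates whenever $m\le n^{1/(\lambda(\log\log n)^3)}$. In that range, by~\cite{LMN}, the tradeoff is optimal up to a constant factor in the distortion. For example, for fixed $0<a<1/2$, embedding doubling sets with distortion $(\log n)^a$ takes dimension $\exp(\Theta((\log n)^{1-2a}))$ in the worst case. The same holds for doubling dimension up to $(\log n)^{2a}/(\log\log n)^4$.

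\parhead{The lower bound.}
Theorem~\ref{thm:lower} gives doubling sets that need dimension $\frac14n^{1-O(\eps\log(1/\eps))}$ at distortion $1+\eps$. In particular, distortion $1+1/(\log n\log\log n)$ already requires dimension $\Omega(n)$.

\parhead{What is not proved.}
Our upper bound does not apply to bounded $D$, or to sets whose doubling dimension exceeds $D^2$. We do not know whether dimension $n^{O(1/D^2)}$ suffices in those cases.

\subsection{Overview of the proofs}

\parhead{Upper bound.}
It is enough to find a random function $G\colon X\to\R$ that is always about $K$-Lipschitz and satisfies
\[
 \Omega(\theta)\,\|x-y\|_1\le\E|G(x)-G(y)|\le O(1)\,\|x-y\|_1,
\]
where $\theta\approx1/D$ and $K=n^{O(\theta^2)}$. Independent copies of $G$ then serve as coordinates. This last step is Maurey's empirical method, which is used in the same way in~\cite{OAI}.

We realize $X$ as a set of vertices of a weighted cube, and start from the linear function whose partial derivatives are the weights. We then add random corrections at smaller and smaller scales. Each correction has mean zero and is too small to change the sign of any partial derivative. A nonnegative martingale has constant expected absolute value, so the corrections do not increase the expected stretch, however many there are. Along the way each partial derivative is multiplied by factors of the form $1\pm O(\theta)$, as in a Riesz product. Its second moment after $O(\log n)$ scales is $n^{O(\theta^2)}$, and this is the source of the exponent.

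The corrections are piecewise affine. Near most points, the current derivatives thus define a new weighted $\ell_1$ metric, and the next correction is built to be Lipschitz in that metric. Since it is again an $\ell_1$ metric, we can separate points at one scale with slope $O(\sqrt{1+\rho})$, where $\rho$ is the logarithmic growth rate of balls at that scale. This is the local-growth form, due to Chang, Naor and Ren~\cite{CNR}, of the Arora--Rao--Vazirani theorem~\cite{ARV}. As in measured descent~\cite{KLMN}, the growth rates add up to $O(\log n)$. We need additional properties, so we give a short direct proof. It uses the maximum of a Gaussian process over a ball, a quantity familiar from proofs of the Arora--Rao--Vazirani theorem (see~\cite{Rothvoss}).

The main difficulty is that reweighting can destroy the doubling property, and then the slope is too large. Where this happens, we also localize the correction in the original metric, working from coarse nets to fine ones. Partial derivatives can now become negative. An optional stopping argument shows that the expected deficit, summed over all scales, is a small constant.

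\parhead{Lower bound.}
The examples of~\cite{BC,ACNN} repeatedly replace every edge of a graph by a cycle. We recurse on only one of the two sides of each cycle. This reduces the number of points greatly, and Regev's entropy argument~\cite{Regev} still applies when the distortion is close to $1$.

\section{Embedding Construction for Large Distortion}

This section proves the upper bound.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $X\subset\ell_1$ have $n\ge4$ points and doubling dimension at most $\lambda$. For every $D\ge C\sqrt\lambda\,(\log\log n)^{3/2}$, the set $X$ embeds with distortion $D$ into $\ell_1^m$, where
\[
 m\le C\,n^{C/D^2}\log^3n .
\]
\end{theorem}

Most of the work goes into Proposition~\ref{prop:range}, which handles a polynomial range of distances.

\subsection{Preliminaries}

\parhead{Weighted cubes.}
Let $Q=[0,1]^N$. For a vector $w\in\R^N$ with positive entries, put
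\[
 \|v\|_w=\sum_jw_j|v_j|,\qquad B_w(x,r)=\{u\in Q:\|u-x\|_w\le r\}.
\]
Inequalities and minima of vectors are taken coordinatewise. Every finite subset of $\ell_1$ is isometric to a subset of $(\{0,1\}^N,\|\cdot\|_\sigma)$ for some $N$ and $\sigma$; this is the usual decomposition into cuts. For $z\in\{0,1\}^N$, the function $u\mapsto\|u-z\|_w$ is \emph{affine} on $Q$, with partial derivatives $\pm w_j$.

We call a continuous function $h\colon Q\to\R$ piecewise affine if at each point $u$ it agrees with a designated member of a finite list of affine functions. We write $\nabla h(u)=(\partial_jh(u))_j$ for the gradient of the designated piece. Two affine functions that differ on a line agree at no more than one of its points, so
\begin{equation}\label{eq:ftc}
 h(y)-h(x)=\int_0^1\big\langle\nabla h(x+r(y-x)),\,y-x\big\rangle\,dr .
\end{equation}
The gradient of a linear combination is defined by linearity.

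\parhead{Parameters.}
Let $L=\lceil\log n\rceil$. We may assume that $n$ exceeds a large absolute constant and that $\lambda\le L$. Set
\begin{gather*}
 A=6L,\qquad W=(A+1)(160A)^\lambda,\qquad \Lambda=5+\sqrt{2\ln W},\qquad \mu=\ln(6W^2L^4),\\
 \eta=\frac{L^{-4}}{2A+4+12\mu\Lambda},\qquad \alpha=10^{-4},\qquad b=\Big\lceil\log\frac{80}{\alpha\eta}\Big\rceil .
\end{gather*}
Then $\Lambda=O(\sqrt{\lambda\log L})$, $b=O(\log L)$ and $20\le b\le L/2$. Fix $\theta$, and define $V$ and $K$, by
\begin{equation}\label{eq:theta}
 0<\theta\le\frac{\alpha}{4\Lambda b},\qquad V=\frac{880\,\theta^2L}{\alpha^2},\qquad K=10e^V .
\end{equation}
Since $\theta/\alpha\le1/400$, we have $K\le2^L$.

\begin{proposition}\label{prop:range}
Let $X\subseteq\{0,1\}^N$ have at most $n$ points, and let $\sigma$ be a positive weight vector. Assume that, for all $r\ge2^{-6L}$ and $\Gamma\ge1$,
\begin{equation}\label{eq:packing}
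 \text{every subset of $X$ with pairwise $\sigma$-distances in $(r,\Gamma r]$ has at most $(8\Gamma)^\lambda$ points.}
\end{equation}
Then there is a random function $G\colon X\to[-1,1]$ with $\E G=0$ such that, for all $x,y\in X$ and $d=\|x-y\|_\sigma$,
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item $|G(x)-G(y)|\le LKd$;
\item $\E|G(x)-G(y)|\le3d$;
\item $\E|G(x)-G(y)|\ge\theta d/25600$ whenever $2^{-2L-1}\le d\le2^{-L}$.
\end{enumerate}
\end{proposition}

Until Section~\ref{sec:final}, $X$ and $\sigma$ are as in the proposition. For $k=0,\dots,A$, fix a maximal set $X_k\subseteq X$ with pairwise $\sigma$-distances greater than $2^{-k}$. For $u\in Q$, let $z_k(u)$ be a $\sigma$-nearest point of $X_k$. Then
\begin{equation}\label{eq:net}
 \|u-z_k(u)\|_\sigma\le\dist_\sigma(u,X)+2^{-k}.
\end{equation}

\subsection{A Correction at a Single Scale}

In the next lemma, $w$ is the current weight vector and $h$ is the correction. The number $\kappa(u)$ says how much of the original weight $\sigma$ must be added to $w$ in order to control the slope of $h$ at $u$.

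\begin{lemma}\label{lem:scale}
Let $\emptyset\ne Y\subseteq X$, $0<w\le K\sigma$ and $2^{-4L}\le s\le1$. For $x\in X$ put
\[
 \rho(x)=\ln\frac{|X\cap B_w(x,32s)|}{|X\cap B_w(x,s/2)|}.
\]
There are a random piecewise affine function $h\colon Q\to[0,12\Lambda s]$ and a random function $\kappa\colon Q\to[0,16K]$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Support.} The functions $h$, $\nabla h$ and $\kappa$ vanish outside $\bigcup_{x\in Y}B_w(x,10s)$.
\item \emph{Slope.} For all $u$ and $j$, $|\partial_jh(u)|\le2\Lambda\,(w_j+\kappa(u)\sigma_j)$. If $u\in X$, then $\Lambda$ can be replaced by $5+\sqrt{2\rho(u)}$.
\item \emph{Cost.} If $\kappa(u)>0$, then $\kappa(u)=2^ks/A$ for some $k\in\{0,\dots,A\}$ with $\dist_\sigma(u,X)<6A2^{-k}$. If moreover $k\ge4$, then $s\le2\|u-z_{k-4}(u)\|_w$.
\item \emph{Separation.} If $x\in Y$, $y\in X$ and $\|x-y\|_w\ge20s$, then $\E|h(x)-h(y)|\ge s/40$.
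\item \emph{Stability.} For each $x\in Y$, with probability at least $1-2L^{-4}$, both $\nabla h$ and $\kappa$ are constant on $B_{w+\kappa(x)\sigma}(x,\eta s)$.
\end{enumerate}
\end{lemma}

The construction uses an ordered list of \emph{anchors}. An anchor $a$ has a center $p_a\in X$ and two numbers $\tau_a,\rho_a\ge0$. The list has two parts.
\begin{itemize}
\item Scan the points $x\in X$ with $\rho(x)\le\ln W$ in nondecreasing order of $\rho(x)$. If the $w$-distance from $x$ to every center chosen so far exceeds $s$, append an anchor with $p_a=x$, $\tau_a=0$ and $\rho_a=\rho(x)$.
\item Then, for $k=0,1,\dots,A$ in turn and for each $z\in X_k$, append an anchor of \emph{level} $k$ with $p_a=z$, $\tau_a=2^ks/A$ and $\rho_a=\ln W$.
\end{itemize}
Both $\tau_a$ and $\rho_a$ are nondecreasing along the list. Each anchor has the affine function
\[
 \delta_a(u)=\frac{\|u-p_a\|_{w+\tau_a\sigma}}{s}.
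\]

\begin{claim}\label{cl:anchors}
For every $x\in X$, some anchor has $\delta_a(x)\le1$ and $\rho_a\le\rho(x)$. Moreover,
\[
 \sum_{a:\ \delta_a(x)\le10}e^{-\rho_a}\le2 .
\]
In particular, at most $2W$ anchors have $\delta_a(x)\le10$.
\end{claim}

\begin{proof}
If $\rho(x)\le\ln W$, the scan provides the required anchor. Otherwise take the anchor of level $A$ centered at $z_A(x)$. It has $\delta_a(x)\le K2^{-6L}/s+1/A\le1$.

Consider the anchors of the first part with $\delta_a(x)\le10$. Their balls $B_w(p_a,s/2)$ are disjoint, and
\[
 B_w(p_a,s/2)\subseteq B_w(x,11s)\subseteq B_w(p_a,32s).
\]
So these anchors contribute at most $1$ to the sum. An anchor of level $k$ with $\delta_a(x)\le10$ has $\|x-p_a\|_\sigma\le10A2^{-k}$. By~\eqref{eq:packing} there are at most $(160A)^\lambda$ of them per level. Hence the second part contributes at most $W\cdot W^{-1}=1$.
\end{proof}

This claim is the only place where the doubling assumption is used.

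\begin{proof}[Proof of Lemma~\ref{lem:scale}]
The kernel $\exp(-\|z-z'\|_w/(10s))$ is a product of positive semidefinite kernels, one for each coordinate. So there are Euclidean unit vectors $(v_z)_{z\in X}$ with these inner products. Draw the following independently:
\begin{itemize}[nosep]
\item a standard Gaussian vector $\gamma$;
\item a uniform number $\beta\in[1,2]$;
\item exponential variables $\zeta_a$ and $\zeta_{a,a'}$ of rate $\mu$, for all anchors $a'\le a$.
\end{itemize}
Let $\Lambda_a=5+\sqrt{2\rho_a}\le\Lambda$. Let $g_a$ be $\langle\gamma,v_{p_a}\rangle$ clipped to $[-\Lambda_a,\Lambda_a]$, and write $\bar\zeta=\min\{\zeta,1\}$. Define the affine functions
\[
 \psi_{a,a}=6-\delta_a,\qquad\psi_{a,a'}=\delta_{a'}-2\quad(a'<a),
\]
\[
 \varphi_{a,a'}=(g_a-\Lambda_a)+(\bar\zeta_a-\bar\zeta_{a,a'}-1)+2\Lambda_a\psi_{a,a'}\quad(a'\le a).
\]
The first bracket lies in $[-2\Lambda_a,0]$ and the second in $[-2,0]$. Call an anchor $a$ \emph{admissible} if $\dist_w(p_a,Y)\le4s$, and set
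\begin{align*}
 h(u)&=s\cdot\max\Big\{0,\ \max_{a\text{ admissible}}\ \min_{a'\le a}\varphi_{a,a'}(u)\Big\},\\
 \kappa(u)&=\max\big\{\tau_a:\ a\text{ admissible},\ \delta_a(u)<6,\ \delta_{a'}(u)>\beta\text{ for all }a'<a\big\},
\end{align*}
with $\max\emptyset=0$. In both formulas $a'$ need not be admissible. Where $h(u)=0$, the designated piece is the zero function. Elsewhere it is $s\varphi_{a,a'}$, where $a$ is the first anchor attaining the maximum and $a'$ is the first attaining the corresponding minimum.

Call $a$ \emph{visible} at $u$ if it is admissible, $\delta_a(u)<6$, and $\delta_{a'}(u)>2$ for all $a'<a$. This condition is deterministic. An admissible anchor that is not visible has $\min_{a'}\varphi_{a,a'}(u)\le0$, so only visible anchors affect $h(u)$. For $x\in Y$, let $a_0$ be the first anchor with $\delta_{a_0}(x)\le4$. It is admissible, and $\psi_{a_0,a'}(x)\ge2$ for all $a'\le a_0$. Therefore
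\begin{equation}\label{eq:positive}
 h(x)/s\ge\min_{a'\le a_0}\varphi_{a_0,a'}(x)\ge2\Lambda_{a_0}-2\ge8\qquad(x\in Y).
\end{equation}

\parhead{Support and slope.}
If $h(u)>0$ or $\kappa(u)>0$, then $u$ is within $w$-distance $6s$ of the center of an admissible anchor. This gives (i). The bound $h\le12\Lambda s$ follows from $\psi_{a,a}\le6$.

If the designated piece at $u$ is $s\varphi_{a,a'}$, then $a$ is visible at $u$, so $\tau_{a'}\le\tau_a\le\kappa(u)$. Hence $|\partial_jh(u)|\le2\Lambda_a(w_j+\kappa(u)\sigma_j)$. If $u\in X$, a visible anchor cannot come after the anchor given by Claim~\ref{cl:anchors}, so $\rho_a\le\rho(u)$. This proves (ii).

\parhead{Cost.}
Suppose that $\kappa(u)=\tau_a>0$, where $a$ is as in the definition of $\kappa$ and has level $k$. From $\delta_a(u)<6$ we get $\dist_\sigma(u,X)<6A2^{-k}$. Let $k\ge4$ and $z=z_{k-4}(u)$. By~\eqref{eq:net}, $\|u-z\|_\sigma\le8A2^{-k}$. The anchor $a'$ of level $k-4$ centered at $z$ precedes $a$, so
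\[
 1<\delta_{a'}(u)=\frac{\|u-z\|_w}{s}+\frac{2^{k-4}}{A}\|u-z\|_\sigma\le\frac{\|u-z\|_w}{s}+\frac12 .
\]
This proves (iii). It also gives $\kappa(u)\le(2^k/A)\cdot2K\|u-z\|_\sigma\le16K$. For $k\le3$ we have $\kappa(u)\le8/A\le1$.

\parhead{Separation.}
Let $v=(v_x-v_y)/\|v_x-v_y\|_2$, and note that $\|v_x-v_y\|_2\le\sqrt2$. The center of an anchor $a$ visible at $x$ is at $w$-distance at most $6s$ from $x$ and at least $14s$ from $y$. Thus
\[
 \langle v,v_{p_a}\rangle\ge(e^{-0.6}-e^{-1.4})/\sqrt2>0.2 .
\]
In the same way, $\langle v,v_{p_a}\rangle<0$ if $a$ is visible at $y$.

Fix the exponential variables, and regard $\Phi(\gamma)=h(x)-h(y)$ as a function of $\gamma$. For each $a$,
\[
 \Pr\big[|\langle\gamma,v_{p_a}\rangle|>\Lambda_a-1\big]\le2e^{-8}e^{-\rho_a}.
\]
By Claim~\ref{cl:anchors}, with probability at least $0.99$ this event occurs for no anchor visible at $x$. In that case, replacing $\gamma$ by $\gamma+v$ raises $g_a$ by at least $0.2$ for each such anchor. By~\eqref{eq:positive}, it raises $h(x)$ by at least $0.2s$, and it cannot raise $h(y)$. Hence $|\Phi(\gamma)|\ge0.1s$ or $|\Phi(\gamma+v)|\ge0.1s$.

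The laws of $\gamma$ and $\gamma+v$ are at total variation distance at most $1/\sqrt{2\pi}<0.4$. So $2\Pr[|\Phi(\gamma)|\ge0.1s]+0.4\ge0.99$, which implies (iv).

\parhead{Stability.}
Let $B=B_{w+\kappa(x)\sigma}(x,\eta s)$. If $\tau_a\le\kappa(x)$, then $|\delta_a(u)-\delta_a(x)|\le\eta$ on $B$. For each of the at most $A+2$ values $\tau$ taken by $\tau_a$, put $f_\tau=\min\{\delta_a:\tau_a=\tau\}$.

For $u\in B$, an anchor with $\delta_a(u)\le\beta$ has its center within $w$-distance $3s$ of $x$, so it is admissible. Consequently
\[
 \kappa(u)=\min\{\tau:f_\tau(u)\le\beta\}
\]
whenever this set is nonempty. It is nonempty at $u=x$ by Claim~\ref{cl:anchors}. Except with probability $(2A+4)\eta$, we have $|f_\tau(x)-\beta|>\eta$ for every $\tau$. Fix such a $\beta$, and fix $\gamma$. Then $\kappa$ is constant on $B$, and no anchor with $\tau_a>\kappa(x)$ is visible anywhere in $B$.

Let $\mathcal I$ consist of the anchors with $\tau_a\le\kappa(x)$ and $\delta_a(x)\le10$, so that $|\mathcal I|\le2W$. An anchor $a'\notin\mathcal I$ with $\tau_{a'}\le\kappa(x)$ has $\delta_{a'}>9$ on $B$. It is therefore not visible there, and $\varphi_{a,a'}>\varphi_{a,a}$ on $B$ for all $a>a'$. Each piece $\varphi_{a,a'}$ with $a,a'\in\mathcal I$ stays within $2\Lambda\eta\le1$ of its value at $x$, and $a_0\in\mathcal I$. By~\eqref{eq:positive}, $h$ is positive on $B$, and its maximum and minimum are attained only within $\mathcal I$.

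It remains to exclude near ties, which we do by the exponential shift argument of~\cite{MPX}. Restrict all anchors to $\mathcal I$. For admissible $a$, say that $(a,a')$ \emph{wins with margin $r$} if
\begin{align*}
 \varphi_{a,a'}(x)&<\varphi_{a,a''}(x)-r&&\text{for all }a''\le a,\ a''\ne a',\\
 \varphi_{a,a'}(x)&>\min_{c'\le c}\varphi_{c,c'}(x)+r&&\text{for all admissible }c\ne a .
\end{align*}
If some pair wins with margin $r=4\Lambda\eta$, it gives the designated piece on all of $B$.

Suppose first that the exponential variables were not truncated. Almost surely, exactly one pair wins with margin $0$. If $(a,a')$ does so, adding $2r$ to $\zeta_a$ and $r$ to $\zeta_{a,a'}$ makes it win with margin $r$. This translation multiplies the joint density by $e^{-3\mu r}$. Summing over the pairs, some pair wins with margin $r$ with probability at least $e^{-3\mu r}\ge1-12\mu\Lambda\eta$.

At most $6W^2$ exponential variables are involved, so truncation matters with probability at most $6W^2e^{-\mu}=L^{-4}$. The total failure probability is at most $(2A+4+12\mu\Lambda)\eta+L^{-4}=2L^{-4}$.
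\end{proof}

\subsection{Combining the Scales}

Let $S_t=2^{-tb}$ and $T=\lceil3L/b\rceil$. The construction runs in stages $t=0,\dots,T$. The \emph{scales} of stage $t$ are the $b$ powers of two in $(S_{t+1},S_t]$. There are at most $L$ stages and at most $4L$ scales, and all scales lie in $[2^{-4L},1]$.

We maintain a field of weight vectors $w_t(u)$, $u\in Q$, with $0<w_t(u)\le K\sigma$. Initially $w_0(u)=\sigma$. Each stage is \emph{active} or \emph{idle}. A stage that follows an active stage is idle, and any other stage is active with probability $1/2$, according to a fresh coin. In an idle stage we put $H_t=0$, $\pi_t=0$ and $w_{t+1}=\bar w_t=w_t$.

In an active stage $t$, call $x\in X$ \emph{regular} if $w_t$ is constant on $B_{w_t(x)}(x,10S_t)$. Split the regular points into classes according to the vector $w=w_t(x)$. Apply Lemma~\ref{lem:scale} independently to each class, with its vector $w$, and to each scale $s$ of the stage. By (i), the functions of a class vanish outside $\{u:w_t(u)=w\}$. Different classes therefore have disjoint supports. Let $h_s$ and $\kappa_s$ be the sums over the classes. With fresh independent uniform signs $\epsilon_s$, define
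\[
 H_t=\theta\sum_s\epsilon_sh_s,\qquad \pi_t=\alpha\max_s\kappa_s,\qquad\bar w_t=w_t+\pi_t\sigma,\qquad w_{t+1}=\min\{\bar w_t+\nabla H_t,\ K\sigma\}.
\]
By (ii), $|\partial_jh_s|\le(2\Lambda/\alpha)\,\bar w_{t,j}$. Also $\pi_t\le16\alpha K\le K$, so $\bar w_t\le2K\sigma$. Together with~\eqref{eq:theta}, this gives
\begin{equation}\label{eq:half}
 |\partial_jH_t|\le\tfrac12\bar w_{t,j}\le K\sigma_j,\qquad\tfrac12\bar w_t\le w_{t+1}\le\tfrac32\bar w_t
\end{equation}
at every point of $Q$. In particular the weights stay positive.

Let $G_t=\sum_{t'<t}H_{t'}$, and let $G=G_{T+1}$. Write $\F_t$ for the history before stage $t$. Because of the random signs, $G_t(u)$ and $\nabla G_t(u)$ are martingales of mean zero for every $u$. Moreover, $|G|\le12\theta\Lambda\sum_ss\le24\theta\Lambda\le1$. Property (a) follows from~\eqref{eq:half} and~\eqref{eq:ftc}. We prove (b) and (c) in the next two subsections.

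\subsection{The Upper-Bound Step}

Let $\Pi(u)=\sum_t\pi_t(u)$ be the total multiple of $\sigma$ added at $u$. By induction on $t$,
\begin{equation}\label{eq:invariant}
 0<w_t(u)\le\nabla G_t(u)+\Big(1+\sum_{t'<t}\pi_{t'}(u)\Big)\sigma\le\nabla G_t(u)+(1+\Pi(u))\,\sigma .
\end{equation}

\begin{lemma}\label{lem:cost}
For every $u\in Q$, we have $\E\,\Pi(u)\le1/50$.
\end{lemma}

\begin{proof}
Let $M=\E\,\Pi(u)$, which is finite. By~\eqref{eq:invariant} and optional stopping, $\E\,w_\nu(u)\le(1+M)\sigma$ for every stopping time $\nu\le T+1$.

We have $\Pi(u)\le\alpha\sum_s\kappa_s(u)$, where $s$ ranges over the scales of all active stages. Group the nonzero terms according to the level $k$ in (iii). The terms with $k\le3$ add up to at most $\sum_s8s/A\le2$.

Now fix $k\ge4$ with $\dist_\sigma(u,X)<6A2^{-k}$, and let $z=z_{k-4}(u)$. Let $\nu$ be the first stage $t$ whose smallest scale is at most $2\|u-z\|_{w_t(u)}$, and let $\nu=T$ if there is none. This is a stopping time. By (iii), no scale of an earlier stage has level $k$. A scale $s$ of level $k$ satisfies $s\le2\|u-z\|_{w_\nu(u)}$: in stage $\nu$ this is (iii), and in later stages it follows from the definition of $\nu$. The scales are distinct powers of two, so the terms of level $k$ add up to at most $4\cdot2^k\|u-z\|_{w_\nu(u)}/A$. By~\eqref{eq:net}, this has expectation at most
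\[
 4(1+M)\,\frac{2^k\dist_\sigma(u,X)+16}{A}.
\]
Summing over these $k$ gives at most $4(1+M)(12+16)$. Hence $M\le\alpha\,(2+112(1+M))$, and so $M\le1/50$.
\end{proof}

By~\eqref{eq:invariant}, the negative part of $\partial_jG(u)$ is at most $(1+\Pi(u))\sigma_j$. Since $\partial_jG(u)$ has mean zero,
\[
 \E|\partial_jG(u)|\le2(1+\E\,\Pi(u))\,\sigma_j\le3\sigma_j .
\]
Integrating along the segment from $x$ to $y$, as in~\eqref{eq:ftc}, proves (b).

\subsection{The Lower-Bound Step}

Fix $x\in X$. We first show that the cap $K\sigma$ removes little weight at $x$. For a coordinate $j$, put
\[
 \xi_{t,j}=\frac{\partial_jH_t(x)}{\bar w_{t,j}(x)}\in[-\tfrac12,\tfrac12],\qquad Z_{t,j}=\prod_{t'<t}(1+\xi_{t',j}).
\]
Then $Z_{t,j}$ is a positive martingale of mean one. Let $Z^*_{t,j}=Z_{t,j}$ if $Z_{t',j}\le K$ for all $t'\le t$, and let $Z^*_{t,j}=0$ otherwise.

\begin{lemma}\label{lem:cap}
We have $w_{t,j}(x)\ge\sigma_jZ^*_{t,j}$ for all $t$, and $\E Z^*_{\nu,j}\ge0.9$ for every stopping time $\nu\le T+1$.
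\end{lemma}

\begin{proof}
The first assertion follows by induction from $w_{t+1,j}(x)\ge\min\{w_{t,j}(x)(1+\xi_{t,j}),K\sigma_j\}$.

Let $n_t(r)=|X\cap B_{w_t(x)}(x,r)|$. For a scale $s$ of an active stage $t$, put $\rho_s=\ln(n_t(32s)/n_t(s/2))$. The two radii differ by a factor of $2^6$, so the sum over the scales of this stage satisfies
\[
 \sum_s\rho_s\le6\ln\frac{n_t(32S_t)}{n_t(S_{t+1})}.
\]
If $t'$ is the next active stage, then $t'\ge t+2$, and $w_{t'}(x)\ge w_t(x)/2$ by~\eqref{eq:half}. Thus $n_{t'}(32S_{t'})\le n_t(S_{t+1})$. The bounds telescope, and the sum of $\rho_s$ over all active stages is at most $6\ln n\le5L$.

Let $V_t$ be the conditional variance of $\xi_{t,j}$, given $\F_t$ and all choices of stage $t$ other than the signs. By (ii), we always have
\[
 \sum_tV_t\le\frac{4\theta^2}{\alpha^2}\sum_s(50+4\rho_s)\le\frac{4\theta^2}{\alpha^2}\cdot220L=V .
\]
The process $Z_{t,j}^2\exp(-\sum_{t'<t}V_{t'})$ is a supermartingale. Hence $\E Z_{\nu',j}^2\le e^V$ for every stopping time $\nu'\le T+1$. Take $\nu'$ to be the minimum of $\nu$ and the first time at which $Z_{t,j}>K$. Then
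\[
 1=\E Z_{\nu',j}=\E Z^*_{\nu,j}+\E\big[Z_{\nu',j};\,Z_{\nu',j}>K\big]\le\E Z^*_{\nu,j}+e^V/K,
\]
and $e^V/K=0.1$.
\end{proof}

Next we show that $x$ is likely to stay regular. Say that $x$ \emph{fails} at an active stage $t$ if it is regular at that stage, but $w_{t+1}$ is not constant on $B_{w_{t+1}(x)}(x,40S_{t+2})$. The field $w_0$ is constant, and active stages are never adjacent. By induction,
\begin{equation}\label{eq:safe}
 \text{if $x$ has not failed before an active stage $t$, then $w_t$ is constant on $B_{w_t(x)}(x,40S_t)$.}
\end{equation}

\begin{claim}\label{cl:fail}
Given $\F_t$, the probability that $x$ fails at stage $t$ is at most $L^{-2}$.
\end{claim}

\begin{proof}
Suppose that the stage is active and $x$ is regular, and let $w=w_t(x)$. For each scale $s$ of the stage, \eqref{eq:half} gives $w_{t+1}(x)\ge\frac\alpha2(w+\kappa_s(x)\sigma)$. By the choice of $b$,
\[
 B_{w_{t+1}(x)}(x,40S_{t+2})\subseteq B_{w+\kappa_s(x)\sigma}(x,\eta s)\subseteq B_w(x,10S_t).
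\]
On the last ball $w_t=w$, so only the class of $x$ contributes there. By (v), with probability at least $1-2bL^{-4}\ge1-L^{-2}$, all the $\nabla h_s$ and $\kappa_s$ are constant on the first ball. In that case so is $w_{t+1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:range}]
Only (c) remains. Let $2^{-2L-1}\le d\le2^{-L}$, and put $\Delta_t=\|x-y\|_{w_t(x)}$. Let $\nu$ be the first $t\le T-2$ with $\Delta_t>S_{t+2}$, and let $\nu=T-2$ if there is none. Since $\Delta_0=d\le S_2$, we have $\nu\ge1$ and $\Delta_{\nu-1}\le S_{\nu+1}$. Let $\mathcal E\in\F_\nu$ be the event that $x$ does not fail before stage $\nu$ and
\[
 S_{\nu+2}<\Delta_\nu\le3S_{\nu+1}.
\]
We claim that
\begin{equation}\label{eq:survive}
 \E[\Delta_\nu;\,\mathcal E]\ge d/2 .
\end{equation}
By optional stopping, Claim~\ref{cl:fail} and the bound $Z_{t+1,j}\le\frac32Z_{t,j}$,
\[
 \E[Z_{\nu,j};\ x\text{ fails before stage }\nu]\le\sum_t\E[Z_{t+1,j};\ x\text{ fails at stage }t]\le\frac{3}{2L}\le0.1 .
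\]
Subtract this from the estimate in Lemma~\ref{lem:cap}, and sum with weights $\sigma_j$ over the coordinates in which $x$ and $y$ differ. We get
\[
 \E[\Delta_\nu;\ x\text{ does not fail before stage }\nu]\ge0.8d .
\]
If $\Delta_\nu\le S_{\nu+2}$, then $\Delta_\nu\le S_T\le2^{-3L}\le0.05d$. If $\Delta_\nu>3S_{\nu+1}$, then~\eqref{eq:half} gives
\[
 \Delta_\nu\le\tfrac32\big(S_{\nu+1}+\pi_{\nu-1}(x)d\big)\le\tfrac12\Delta_\nu+\tfrac32\Pi(x)d .
\]
So $\Delta_\nu\le3\Pi(x)d$, and by Lemma~\ref{lem:cost} this case contributes at most $0.06d$. This proves~\eqref{eq:survive}.

Condition on $\F_\nu$, and suppose that $\mathcal E$ holds. Let $s$ be the power of two with $20s\le\Delta_\nu<40s$. It is a scale of some stage $t^*\in\{\nu+1,\nu+2\}$, and $t^*\le T$. With probability at least $1/8$, stages $\nu,\dots,t^*-1$ are idle and stage $t^*$ is active.

In that case $w_{t^*}=w_\nu$. By~\eqref{eq:safe}, $x$ is regular and $w_{t^*}(y)=w_{t^*}(x)$. Thus $h_s(x)$ and $h_s(y)$ are both values of the function built for the class of $x$. By (iv), $|h_s(x)-h_s(y)|$ has conditional expectation at least $s/40\ge\Delta_\nu/1600$. Averaging over the sign $\epsilon_s$ gives
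\[
 \E\big[\,|G_{t^*+1}(x)-G_{t^*+1}(y)|\ \big|\ \F_\nu\big]\ge\frac18\cdot\frac{\theta\Delta_\nu}{1600}\qquad\text{on }\mathcal E .
\]
The process $|G_t(x)-G_t(y)|$ is a submartingale and $t^*$ is determined by $\F_\nu$, so the same bound holds with $G$ in place of $G_{t^*+1}$. Now (c) follows from~\eqref{eq:survive}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Realize $X$ in $\{0,1\}^N$ with weights $\sigma$. We can take $N\le2^n$, which settles the case of bounded $n$. For large $n$ we may assume that $D\le L$. Put $\theta=5\cdot10^6/D$. If $C$ is large enough, the hypothesis on $D$ implies~\eqref{eq:theta}.

\parhead{Covering all distances.}
Let $U_i=2^{iL}$, and consider the finitely many $i\in\mathbb Z$ for which some distance in $X$ lies in $(U_{i-2},U_{i-1}]$. For each such $i$, delete every coordinate that separates two points at distance at most $2^{-9L}U_i$. The deleted weight is at most $n^22^{-9L}U_i\le2^{-7L}U_i$. Divide the remaining weights by $U_i$.

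The resulting set satisfies~\eqref{eq:packing}. Indeed, let $r\ge2^{-6L}$, and take points whose new pairwise distances lie in $(r,\Gamma r]$. Their original distances lie in $(rU_i,2\Gamma rU_i]$. By doubling, they are covered by at most $(8\Gamma)^\lambda$ balls of radius $rU_i/2$, and each ball contains at most one of them.

Let $G^{(i)}$ be independent functions given by Proposition~\ref{prop:range} for these sets, regarded as functions on $X$. Put $F=\sum_iU_iG^{(i)}$, and consider points $x\ne y$ at distance $d$.
\begin{itemize}[nosep]
\item The terms with $U_i\ge2^{9L}d$ take equal values at $x$ and $y$.
\item The terms with $U_i<d$ contribute at most $4d$ in total to $|F(x)-F(y)|$.
\item At most nine terms remain. Part (c) applies to the one with $U_{i-2}<d\le U_{i-1}$, since the deletion removes at most half of the distance $d$.
\end{itemize}
The terms are independent and have mean zero, so Jensen's inequality transfers the lower bound in (c) to the sum. We obtain
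\[
 |F(x)-F(y)|\le13LKd,\qquad\frac{\theta d}{51200}\le\E|F(x)-F(y)|\le31d .
\]

\parhead{Sampling.}
Take independent copies $F_1,\dots,F_m$ of $F$, with $m=O(L^2K/\theta)$. By the Chernoff bound and a union bound over the pairs, with positive probability every average $\frac1m\sum_l|F_l(x)-F_l(y)|$ lies between $\frac12$ and $\frac32$ times its mean. A multiple of $x\mapsto(F_1(x),\dots,F_m(x))$ is then an embedding with distortion at most $3\cdot31\cdot51200/\theta\le D$. Finally, $K=10\,n^{O(1/D^2)}$ and $1/\theta\le L$, which gives the stated bound on $m$. \qed

\section{Dimension Lower Bound for Small Distortion}

Let $H_2$ be the binary entropy function, so that $H_2(2\eps)=O(\eps\log(1/\eps))$.

\begin{theorem}\label{thm:lower}
For every power of two $n\ge4$ there is an $n$-point set $X\subset\ell_1$ of doubling dimension $O(1)$ with the following property. If $0<\eps\le1/4$ and $X$ embeds into $\ell_1^m$ with distortion $1+\eps$, then
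\[
 m\ge\tfrac14\,n^{1-H_2(2\eps)} .
\]
\end{theorem}

Write $q=n/2=2^t$. For $0\le i\le q$, let $x_i\in\{0,1\}^q$ consist of $i$ ones followed by zeros. For each dyadic interval $I=[a,a+2\ell]\subseteq[0,q]$ with $\ell\ge1$, let
\[
 y_I=x_a-x_{a+\ell}+x_{a+2\ell}.
\]
The set $X$ consists of the $q+1$ points $x_i$ and the $q-1$ points $y_I$. The points $x_a,x_{a+\ell},x_{a+2\ell},y_I$ form a quadrilateral with sides $\ell$ and diagonals $2\ell$.

\begin{claim}
The set $X$ has doubling dimension $O(1)$.
\end{claim}

\begin{proof}
On the $2\ell$ coordinates of $I$, the vector $y_I$ reads $0^\ell1^\ell$. It is therefore at distance at least $\ell$ from every $x_i$, and from every other $y_J$ with $|J|\ge|I|$. If $|J|<|I|$, then $y_J$ is within $\ell/2$ of some $x_i$. So $y_I$ is at distance at least $\ell/2$ from all other points.

Consider a ball of radius $r$ with more than one point. Each $y_I$ in it has $\ell\le4r$. The Hamming weights of its points lie in an interval of length $2r$, and the weight of $y_I$ is the midpoint of $I$. Hence the ball contains only $O(1)$ points $y_I$ with $\ell>r/8$. Its other points lie within $r/8$ of a segment of the path $(x_i)$ of length at most $3r$. They are covered by $O(1)$ balls of radius $r/2$.
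\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For real numbers $p_0,p_1,p_2,y$ we have
\begin{equation}\label{eq:quad}
 |p_0-p_2|+|p_1-y|\le|p_0-y|+|y-p_2|+\max\{|p_1-p_0|,|p_2-p_1|\}.
\end{equation}
This is clear if $y$ lies between $p_0$ and $p_2$. Moving $y$ a distance $r$ beyond that segment adds $2r$ to the right side and at most $r$ to the left.

Let $f=(f_1,\dots,f_m)$ be the embedding. For a dyadic interval $I$ of length $2\ell$, let $P_{I,c}$ and $P'_{I,c}$ be the total variations of $f_c$ along the path $(x_i)$ over the two halves of $I$. Apply~\eqref{eq:quad} to the values of $f_c$ at $x_a,x_{a+\ell},x_{a+2\ell},y_I$, and sum over $c$. This gives
\[
 \sum_c\max\{P_{I,c},P'_{I,c}\}\ge4\ell-2(1+\eps)\ell .
\]
Since $\sum_c(P_{I,c}+P'_{I,c})\le2(1+\eps)\ell$, it follows that
\begin{equation}\label{eq:min}
 \sum_c\min\{P_{I,c},P'_{I,c}\}\le4\eps\ell .
\end{equation}

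Choose a random pair $(\mathbf i,\mathbf c)\in\{0,\dots,q-1\}\times\{1,\dots,m\}$ with probability proportional to $|f_c(x_{i+1})-f_c(x_i)|$. The normalizing constant is at least $q$. Each value of $\mathbf i$ has probability at most $2/q$, so its entropy satisfies $H(\mathbf i)\ge t-1$.

Given $\mathbf c$ and an initial segment of the binary digits of $\mathbf i$, guess the more likely value of the next digit. The initial segment specifies one of $q/(2\ell)$ intervals of length $2\ell$. By~\eqref{eq:min}, the guess is wrong with probability at most
\[
 \frac{q}{2\ell}\cdot\frac{4\eps\ell}{q}=2\eps .
\]
Fano's inequality and the chain rule give $H(\mathbf i\mid\mathbf c)\le tH_2(2\eps)$. Therefore
\[
 \log m\ge H(\mathbf i)-H(\mathbf i\mid\mathbf c)\ge t\,(1-H_2(2\eps))-1 .
\]
The theorem follows because $t=\log n-1$.
\end{proof}

\end{document}
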